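# Spectral gap and Hall quantization in two-dimensional Coulomb insulators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Proofs that a band insulator keeps its spectral gap under weak interactions have assumed that the interaction is absolutely summable. The Coulomb interaction is not. Does the gap survive when electrons repel each other through an unscreened $1/r$ potential? Is the Hall conductance still quantized? We answer both questions for periodic tight-binding models in two dimensions. Below a coupling strength that does not depend on the volume, the ground state is unique and uniformly gapped. Its Hall conductance equals the Chern number of the filled bands, up to an error smaller than any inverse power of the system size. The proof follows the witness-and-rotation argument that Lei and Vu used for sparse PCA.

## 1. Introduction

A band insulator is a system of free fermions whose Fermi level lies in a spectral gap. Its many-body ground state is unique and is separated from the rest of the spectrum, uniformly in the volume. This gap underlies the integer quantum Hall effect [Thouless et al. (1982), Avron and Seiler (1985), Niu, Thouless and Wu (1985)]. Since electrons interact, it is important to know that interactions do not close it.

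Much is known when the interaction has short range. There are stability theorems for product and frustration-free ground states [Yarotsky (2006), Bravyi, Hastings and Michalakis (2010), Michalakis and Zwolak (2013), Nachtergaele, Sims and Young (2021)] and for free fermions [Hastings (2019), De Roeck and Salmhofer (2019)]. The Hall conductance is quantized if a gap is assumed [Hastings and Michalakis (2015), Bachmann et al. (2018)] or if the interaction is weak [Giuliani, Mastropietro and Porta (2017)]. For particular models, stability extends to absolutely summable long-range interactions [Lapa and Levin (2023), Yin and Lucas (2025)].

All of these results require the total strength of the terms acting on one site to be bounded. For a potential $|x|^{-\alpha}$ in dimension $d$, this means $\alpha>d$. Electrons in a plane have $\alpha=1$ and $d=2$, and the total strength then grows linearly with the side of the sample. To our knowledge, it has remained open whether the gap is stable in this case, and whether the Hall conductance is quantized.

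In the first part of this paper, we prove that the gap is stable (Theorems 1 and 2). The argument is modeled on Lei and Vu (2015). They construct a candidate principal subspace, the *witness*, by solving a restricted problem. They then rotate the population matrix so that its principal subspace is the candidate. The rotated "signal" keeps its spectrum, and the remaining "noise" leaves the candidate invariant, so a spectral bound on the noise certifies optimality. Rotations play a similar role in the earlier work of Bravyi, Hastings and Michalakis (2010). The separation of construction from certification suits the Coulomb problem. The witness involves only neutral clusters of excitations, whose fields are summable. Free charges enter only in the certificate, where square summability is enough.

The second part concerns the Hall conductance. We prove that it is quantized and unchanged by the interaction (Theorem 3), without assuming a gap and without averaging over fluxes.

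Section 2 gives the background. The results are stated in Sections 3 and 4 and discussed in Section 5. Proofs are in the Appendix.

**Notation.** Let $\mathbb L\subset\mathbb R^d$ be a lattice of unit covolume with reciprocal lattice $\mathbb L^*$. Put $\Lambda=\mathbb L/L\mathbb L$ and $\mathbb T=\mathbb R^d/L\mathbb L$. On these sets, $|x|$ is the distance to the origin. We write $\nabla_rv(y)=v(y+r)-v(y)$, and $\mathrm d\Gamma$ for second quantization. Constants $C,c>0$ may change from line to line. They never depend on $L$, on the coupling $\lambda\in[0,1]$ or on the flux parameter $\vartheta$ introduced below.

## 2. Preliminaries

### 2.1. Band insulators

Each cell $x\in\Lambda$ carries $\nu$ orbitals $u=(x,i)$ at positions $x+s_i$, where $s_1,\dots,s_\nu$ lie in a unit cell. We also write $u$ for the position, and $n_u$ for the occupation number. The hopping, with the Fermi level subtracted, is given by a Hermitian $\nu\times\nu$ Bloch matrix $h(k)$.

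**Condition 1 (BG).** The matrix $h$ satisfies the *band gap* condition if it is real analytic and $\mathbb L^*$-periodic, and for some $\gamma>0$ no $h(k)$ has an eigenvalue in $(-\gamma,\gamma)$.

This includes the gapped Haldane model and the Hofstadter model at rational flux with the Fermi level in a gap. For $\vartheta\in\mathbb R^d$, let $h_\vartheta$ be the operator on $\ell^2(\Lambda;\mathbb C^\nu)$ with symbol $h(k+\vartheta)$. The parameter $\vartheta$ threads magnetic flux through the torus.

### 2.2. Interactions

We study the following operator on fermionic Fock space:
$$
H=\mathrm d\Gamma(h_\vartheta)+\frac\lambda2\sum_{u,u'}\big[v(u-u')+w(u,u')\big]n_un_{u'}. \tag{1}
$$
Here $v$ is a function on $\mathbb T$ and carries the long-range part. The kernel $w$ is real, symmetric and translation invariant, with $\max_u\sum_{u'}|w(u,u')|\le C$.

**Example 1 (Power laws).** Let $\phi_s(y)=e^{-|y|^2/s^2}$. Then $|y|^{-\alpha}=c_\alpha\int_0^\infty s^{-\alpha-1}\phi_s(y)\,ds$ for $\alpha>0$. The scales $s<1$ give a summable interaction between distinct positions. The remaining scales, periodized with a neutralizing background, give
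$$
v=c_\alpha\int_1^\infty s^{-\alpha-1}\Phi_s\,ds,\qquad \Phi_s(y)=\sum_{z\in L\mathbb L}\phi_s(y+z)-L^{-d}\!\int\phi_s. \tag{2}
$$

**Example 2 (Coulomb interaction).** For $d=2$, the periodic Coulomb potential is
$$
v_{\rm C}(y)=L^{-2}\sum_{0\ne k\in\mathbb L^*/L}\frac{2\pi}{|k|}e^{ik\cdot y}=c_1\int_0^\infty s^{-2}\Phi_s(y)\,ds .
$$
The *Coulomb Hamiltonian* is $\mathrm d\Gamma(h_\vartheta)+\frac\lambda2\sum_{u\ne u'}v_{\rm C}(u-u')n_un_{u'}$. Orbitals that share a position, such as two spin states, are given any fixed finite interaction.

### 2.3. Particles, holes and charges

Adding auxiliary orbitals makes the Fermi sea a product state and the hopping diagonally dominant.

**Lemma 1.** *Under (BG) there are $M$, $\kappa_0>0$, periodic isometries $J(k):\mathbb C^\nu\to\mathbb C^{2M}$ and periodic Hermitian $M\times M$ matrices $g_+(k)\ge\gamma$ such that:*

1. *$gJ=Jh$, where $g=g_+\oplus(-g_+)$.*
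2. *$g_+=\Delta+g_1$, where $\Delta\ge\gamma$ is constant and diagonal, and the Fourier coefficients of $g_1$ satisfy $\max_j\sum_{i,x}|\check g_{1,ij}(x)|e^{\kappa_0|x|^{1/2}}\le\gamma/4$.*
3. *The Fourier coefficients of $J$ are $O(e^{-c|x|^{1/2}})$.*

The proof is in Section A.2. We shift these symbols by $\vartheta$ and regard them as operators on the torus. Their kernels are then multiplied by phases and periodized, which preserves the bounds.

The enlarged system has fermion modes $f_\alpha$ located at cells $x_\alpha$. In the first block of $g$, put $a_\alpha=f_\alpha$ and $\iota_\alpha=1$. In the second, put $a_\alpha=f_\alpha^*$ and $\iota_\alpha=-1$. The Fermi sea $\Omega$ of $g$ is annihilated by every $a_\alpha$. Define
$$
n_\alpha=a_\alpha^*a_\alpha,\qquad N=\sum_\alpha n_\alpha,\qquad q_x=\sum_{x_\alpha=x}\iota_\alpha n_\alpha,\qquad Q=\sum_xq_x .
$$
For charge distributions $m,m'$, write $D(m,m')=\sum_{y,y'}v(y-y')m(y)m'(y')$. Colons around a quadratic operator mean that its expectation in $\Omega$ is subtracted. Our "signal" is
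$$
H_0={:}\mathrm d\Gamma(g){:}+\tfrac\lambda2D(q,q)=H_{\rm d}+K,\qquad H_{\rm d}=\sum_\alpha\Delta_\alpha n_\alpha+\tfrac\lambda2D(q,q), \tag{3}
$$
where $K$ is the hopping that comes from $g_1$. If $v$ is positive definite, then $H_0\Omega=0$, $H_0\ge\gamma N$ and $H_{\rm d}\ge\gamma N$.

## 3. Stability of the gap

We replace summability of $v$ by positivity and by conditions on its differences. Let $\mathcal R$ consist of a basis of $\mathbb L$ together with $s_1,\dots,s_\nu$.

**Condition 2 (LRC).** A real, even, positive definite $v$ satisfies the *long-range condition* if, for all $r\in\mathcal R$, $y,y'\in\mathbb R^d$ and $f:\Lambda\to\mathbb C$:

(i) $|\sum_{z\in\Lambda}v(y+z)|\le C$;

(ii) $\sum_{z\in\Lambda}|\nabla_r\nabla_{y'}v(y+z)|\le C|y'|^{1/2}$;

(iii) $\|(\nabla_rv)*f\|_{\ell^p(\Lambda)}\le C\|f\|_{\ell^p(\Lambda)}$ for $2\le p\le4$.

Part (i) expresses the neutralizing background. Part (ii) says that the field of a dipole is summable. The field of a single charge need not be summable, and (iii) only asks that it act as a bounded singular integral.

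We first state a general result and then specialize it.

**Theorem 1 (Stability).** *Assume (BG) and (LRC). There are $\lambda_0,C>0$, with $C\lambda_0<\gamma$, such that the following holds for all $L$, all $\vartheta$ and $0\le\lambda\le\lambda_0$. The operator (1) has a unique ground state in Fock space, with the same particle number as at $\lambda=0$. The gap above it is at least $\gamma-C\lambda$. Among states with that particle number, the gap is at least $2(\gamma-C\lambda)$.*

The proof embeds $H$, up to a constant, in an operator $\tilde H=H_0+W$ on the enlarged system. It has two main steps.

*The witness.* We construct an eigenvector $e^T\Omega$ of $\tilde H$, where $T$ creates neutral clusters. This ansatz is due to Coester and Kümmel (1960), and was used rigorously by Kirkwood and Thomas (1983). A direct contraction estimate fails, because a widely separated particle and hole create further pairs through a field whose $\ell^1$ norm grows with their separation. We remove the terms responsible by dressing each charge with its polarization cloud, in the spirit of Lee, Low and Pines (1953). The iteration is that of Kolmogorov (1954), with the electric field in the role of the action variable. De Roeck and Schütz (2017) used a KAM iteration for short-range spin systems.

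*The rotation.* At this point the witness is not known to be a ground state. We find a unitary $U$ that maps $\Omega$ to a multiple of it, and write
$$
\tilde H-E_0=UH_0U^*+UW'U^*=\text{“signal”}+\text{“noise”}, \tag{4}
$$
where $E_0$ is the eigenvalue of the witness. The noise annihilates the witness. From this we deduce $W'\ge-C\lambda N$, which proves minimality, uniqueness and the gap together.

**Theorem 2 (Coulomb insulators).** *Let $d=2$ and assume (BG). Then the conclusions of Theorem 1 hold for the Coulomb Hamiltonian.*

*Proof.* Take $v$ from (2) with $\alpha=1$. By Lemma 6, it satisfies (LRC) and $v(0)\le C$. Moreover,
$$
v_{\rm C}(y)-v(y)=\sum_{z\in L\mathbb L}\frac{\operatorname{erfc}|y+z|}{|y+z|}-\frac{2\sqrt\pi}{L^2},
$$
which is uniformly summable over distinct positions. This difference and the bounded corrections at coinciding positions form an admissible $w$. ∎

**Remark 1.** The sign of $\lambda$ matters. Filling one half of the torus and emptying the other gives a Coulomb energy of order $\lambda L^3$. For every $\lambda<0$, the ground state energy per cell therefore tends to $-\infty$. A perturbative estimate that depends only on $|\lambda|$ cannot be uniform in the volume.

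**Remark 2.** By Lemma 6, Theorem 1 covers repulsive power laws with $\alpha\ge d-1$ and $\alpha>0$ in every dimension. This includes the $1/r$ interaction in one dimension.

## 4. Hall conductance

Let $d=2$, and let $\mathsf P(\vartheta)$ be the ground state projector of $H$. In units of $e^2/h$, the Kubo formula for the Hall conductance is the adiabatic curvature
$$
\sigma_{\rm H}(\vartheta)=\frac{2\pi i}{L^2}\operatorname{Tr}\big(\mathsf P[\partial_1\mathsf P,\partial_2\mathsf P]\big).
$$
Let $P_-(k)$ be the negative spectral projector of $h(k)$. The Chern number of the filled bands is the integer
$$
\mathrm{Ch}=\frac{i}{2\pi}\int_{\mathbb R^2/\mathbb L^*}\operatorname{tr}\big(P_-[\partial_1P_-,\partial_2P_-]\big)\,dk .
$$

**Theorem 3 (Quantization).** *In the setting of Theorem 1 with $d=2$, and in particular for the Coulomb Hamiltonian, there is $\lambda_0>0$ such that for every $j\ge1$,*
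$$
|\sigma_{\rm H}(\vartheta)-\mathrm{Ch}|\le C_jL^{-j}\qquad\text{for all }L,\ \vartheta\text{ and }0\le\lambda\le\lambda_0 .
$$

The proof is in Section A.2. Once the gap is known, the argument of Avron and Seiler (1985) and Niu, Thouless and Wu (1985) identifies the average of $\sigma_{\rm H}$ over $\vartheta$. Smoothness of the rotation in $\vartheta$ removes the averaging.

## 5. Discussion

The interaction is handled in three ways. The energy of the charges is positive and stays in the signal. The interaction between dipoles is summable. The coupling between charges and dipoles is a singular integral, which is controlled in $\ell^p$ for $p\ge2$.

Our results concern periodic lattice models at weak coupling. Periodicity ensures that a static polarization is uniform, so that it couples only to the total charge. We do not treat disorder or the continuum Schrödinger operator. Nor do we treat the Coulomb interaction in three dimensions, where (LRC) fails and the interaction between dipoles is no longer summable.

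## Appendix: Technical proofs

### A.1. Proof of Theorem 1

#### A.1.1. Monomials and norms

A *word* $\omega$ is a product of $|\omega|$ factors $a_\alpha$ or $a_\alpha^*$. Its *displacement* $m_\omega\in\mathbb Z^\Lambda$ is defined by $[q_x,\omega]=m_\omega(x)\omega$. The word is *neutral* if $\sum_xm_\omega(x)=0$, and then $|\omega|$ is even. For a set $A$ of modes, $a_A^*$ and $a_A$ denote ordered products, and $m_A$ is the displacement of $a_A^*$. Define the *size* of a neutral word by
$$
\sigma(\omega)=1+|\omega|+\ell(m_\omega),\qquad \ell(m)=\min\Big\{\sum_i|x_i-y_i|^{1/2}:m=\sum_i(\delta_{x_i}-\delta_{y_i})\Big\}.
$$
Size is subadditive under products. It is invariant under adjoints and under the translations $\tau_z$.

For $e=(x,r)\in\Lambda\times\mathcal R$, let $\xi_e=\delta_{x+r}-\delta_x$ and $F_e(m)=D(m,\xi_e)$. The *field* $F_e=F_e(q)$ is an operator that is diagonal in the occupation basis, and $F_e\Omega=0$. A *monomial* is a neutral word followed by a product of fields. Its size and displacement are those of its word. We write $\widehat X=\sum_{z\in\Lambda}\tau_zX$.

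Part (ii) of (LRC) gives, for neutral $\omega$,
$$
[F_e,\omega]=F_e(m_\omega)\,\omega,\qquad \sum_e|F_e(m_\omega)|\le C\sigma(\omega). \tag{5}
$$
Parts (iii) and (i), together with $|q_x|\le M$, give
$$
\sum_e|F_e|^p\le CN\quad(2\le p\le4),\qquad \widehat{F_e}=c_eQ,\quad|c_e|\le C. \tag{6}
$$
A neutral $m$ is a signed sum of at most $C\ell(m)^2$ dipoles $\xi_e$. Since $[D(q,q),\omega]=\omega\{2D(q,m_\omega)+D(m_\omega,m_\omega)\}$, it follows that
$$
[H_{\rm d},\omega]=\omega\Big(b+\sum_eb_eF_e\Big),\qquad |b|+\sum_e|b_e|\le C\sigma(\omega)^3. \tag{7}
$$

We use six classes of monomials.

| Class | Monomials |
|---|---|
| $\mathcal W$ | neutral words |
| $\mathcal W_1$ | neutral words followed by at most one field |
| $\mathcal D$ | neutral $a_A^*a_BF_{e_1}\cdots F_{e_k}$ of *order* $\lvert B\rvert+k\le4$ |
| $\mathcal C$ | those in $\mathcal D$ of order zero |
| $\mathcal G$ | those in $\mathcal D$ with $B=\varnothing$ and $k\le1$ |
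| $\mathcal N$ | those in $\mathcal D$ with $B\ne\varnothing$ or $k\ge2$ |

The *cost* of a countable sum $\sum c_jX_j$ of monomials is $\sum|c_j|e^{\kappa\sigma(X_j)}$. Each class also names the space of operators $X=\sum c_j\widehat{X_j}$ with all $X_j$ in that class. The norm $\|X\|_\kappa$ in that space is the infimum of the costs of such representations.

These spaces are quotients of weighted $\ell^1$ spaces, so they are complete. For fixed $L$, convergence in them implies convergence of operators. Every element of $\mathcal D$ splits into a part in $\mathcal G$ and a part in $\mathcal N$, and elements of $\mathcal N$ annihilate $\Omega$. We write $\equiv$ for equality modulo multiples of $1$ and $Q$, both of which commute with all monomials.

By Lemma 2, it is enough to study $\tilde H=H_0+W$, where $W$ is self-adjoint and $\|W\|_{\kappa_0}\le\varepsilon$ in both $\mathcal D$ and $\mathcal W_1$. We treat any such $W$ with $\varepsilon$ small. In the application, $\varepsilon=C\lambda$.

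#### A.1.2. Existence of a witness

Let $\kappa_n=\kappa_0(1+2^{-n})/2$. We construct $G_n\in\mathcal G$ such that $Y_n=e^{G_0}\cdots e^{G_{n-1}}$ satisfies
$$
Y_n^{-1}\tilde HY_n\equiv H_0+R_n+P_n,\qquad R_n\in\mathcal N,\quad P_n\in\mathcal G. \tag{8}
$$
For $n=0$, split $W=R_0+P_0$ with both norms at most $2\varepsilon$. Put $\varepsilon_n=\|P_n\|_{\kappa_n}$ and $\delta=(\kappa_n-\kappa_{n+1})/2$.

Suppose $\|R_n\|_{\kappa_n}\le c_0$, with $c_0$ as in Lemma 4. That lemma gives $G_n$ and $R'\in\mathcal N$, of norm at most $C\delta^{-8}\varepsilon_n$ at $\kappa_n-\delta$, such that $[H_0+R_n,G_n]+P_n\equiv R'$. With $\operatorname{ad}X=[X,G_n]$,
$$
e^{-G_n}(H_0+R_n+P_n)e^{G_n}\equiv H_0+R_n+R'+\sum_{j\ge1}\Big(\frac{\operatorname{ad}^jP_n}{j!}+\frac{\operatorname{ad}^j(R'-P_n)}{(j+1)!}\Big).
$$
If $\delta^{-13}\varepsilon_n$ is small, Lemma 3 bounds the series in $\mathcal D$ at $\kappa_{n+1}$ by $C\delta^{-21}\varepsilon_n^2$. Its part in $\mathcal G$ is $P_{n+1}$, and its part in $\mathcal N$ is added to $R_n+R'$ to form $R_{n+1}$. Thus there is $C_1$ such that, as long as $C_1^{n+1}\varepsilon_n\le1$,
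$$
\varepsilon_{n+1}\le C_1^{n+1}\varepsilon_n^2,\qquad \|G_n\|_{\kappa_{n+1}}+\|R_{n+1}-R_n\|_{\kappa_{n+1}}\le C_1^{n+1}\varepsilon_n. \tag{9}
$$
The numbers $y_n=C_1^{n+2}\varepsilon_n$ satisfy $y_{n+1}\le y_n^2$. For small $\varepsilon$ the induction therefore continues, with $\|R_n\|_{\kappa_n}\le C\varepsilon\le c_0$ and $\sum_n\|G_n\|_{\kappa_0/2}\le C\varepsilon$.

It follows that $Y_n$ converges to an invertible $Y$. Applying (8) to $\Omega$ and letting $n\to\infty$ shows that $\psi=Y\Omega$ is an eigenvector of $\tilde H$. Call its eigenvalue $E_0$.

Let $T_n\in\mathcal C$ be the field-free part of a representation of $G_n$ whose cost is at most twice the norm. Then $G_n\Omega=T_n\Omega$. With $Y_n(t)=Y_ne^{tG_n}$,
$$
\frac d{dt}Y_n(t)\Omega=\big(Y_n(t)T_nY_n(t)^{-1}\big)\,Y_n(t)\Omega .
$$
By Lemma 3, the operator in parentheses lies in $\mathcal C$, with norm at most $C\|G_n\|_{\kappa_0/2}$ at $\kappa_0/4$. Elements of $\mathcal C$ commute with each other. Integrating in $t$ and summing in $n$ gives
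$$
\psi=e^T\Omega,\qquad T\in\mathcal C,\qquad\|T\|_{\kappa_0/4}\le C\varepsilon. \tag{10}
$$
In particular, $\langle\Omega,\psi\rangle\ne0$ and $Q\psi=0$.

#### A.1.3. Construction of the rotation

For $A\in\mathcal W$, let $\pi A$ be the creation polynomial without constant term such that $(\pi A)\Omega=A\Omega-\langle\Omega,A\Omega\rangle\Omega$. A word is sent to zero or to a signed creation word of no larger size, so $\pi$ is a contraction. Put
$$
S=\pi A-(\pi A)^*,\qquad B=A-S .
$$
Then $S$ is anti-Hermitian, $B\Omega\in\mathbb C\Omega$, and both have norm at most $3\|A\|_\kappa$.

Given a continuous path $A(t)$ on $[0,1]$, solve $\dot X=AX$, $\dot V=SV$ and $\dot Z=BZ$ with initial value $1$. Then $V$ is unitary and $Z$ preserves $\mathbb C\Omega$. For $X_+=V^{-1}XZ^{-1}$, we obtain
$$
X\Omega\propto VX_+\Omega,\qquad \dot X_+=A_+X_+,\qquad A_+=V^{-1}BV-X_+BX_+^{-1}.
$$
Both terms of $A_+$ are conjugates of $B$. Applying Lemma 3 to each conjugation gives
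$$
\sup_t\|A_+\|_{\kappa-3\delta}\le C\delta^{-5}\sup_t\|A\|_\kappa^2,
$$
provided that $\delta^{-5}\sup_t\|A\|_\kappa$ is small.

Start with $A=T$ and iterate, letting $\kappa$ decrease geometrically from $\kappa_0/4$ to $\kappa_0/8$. The convergence is quadratic, as in (9). At stage $n$ we have $\psi\propto V_0(1)\cdots V_{n-1}(1)X_n(1)\Omega$, and $X_n(1)\to1$. Hence $U=\lim V_0(1)\cdots V_n(1)$ is unitary, commutes with $Q$, and satisfies
$$
U\Omega\propto\psi,\qquad\sum_n\int_0^1\|S_n(t)\|_{\kappa_0/8}\,dt\le C\varepsilon. \tag{11}
$$

#### A.1.4. Uniqueness and the gap

Each partial product defining $U$ is the endpoint of a propagator $\dot V=SV$, obtained by concatenating the paths $S_n$. For such a propagator,
$$
V^*H_0V-H_0=\int V(t)^*[H_0,S(t)]V(t)\,dt .
$$
We bound $[H_{\rm d},S]$ in $\mathcal W_1$ by (7), and we bound $[K,S]$ and the conjugations by Lemma 3. The same lemma bounds $V^*WV$. Passing to the limit with (11),
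$$
U^*\tilde HU=H_0+W'',\qquad W''\in\mathcal W_1,\qquad\|W''\|_{\kappa_0/16}\le C\varepsilon .
$$
The operator $W''$ is self-adjoint and $W''\Omega=E_0\Omega$. This is (4) with $W'=W''-E_0$. Lemma 5 now gives
$$
U^*(\tilde H-E_0)U\ge H_0-C\varepsilon N\ge(\gamma-C\varepsilon)N .
$$
On $\Omega^\perp$ we have $N\ge1$, and $N\ge2$ if also $Q=0$. So $\psi$ is the unique ground state of $\tilde H$, with the stated gaps.

The physical subspace of Lemma 2 reduces $\tilde H$ and contains $\Omega$. Since the ground state is unique and $\langle\Omega,\psi\rangle\neq0$, this subspace contains $\psi$. Restricting to it proves Theorem 1. ∎

#### A.1.5. Auxiliary lemmas

**Lemma 2.** *After decreasing $\kappa_0$, there is a self-adjoint $W$ with $\|W\|_{\kappa_0}\le C\lambda$ in both $\mathcal D$ and $\mathcal W_1$ and with the following property. The operator $H_0+W$ has an invariant subspace containing $\Omega$ on which it equals $H$ up to a constant. On this subspace, $Q$ is the particle number minus that of the Fermi sea of $h_\vartheta$.*

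*Proof.* Let $\Pi=1-JJ^*$, and let $1_x$ project onto the modes of cell $x$. For $u=(x,i)$ put
$$
p_u=J|u\rangle\langle u|J^*+\nu^{-1}\Pi1_x\Pi,\qquad\rho_u={:}\mathrm d\Gamma(p_u){:}\,.
$$
Then $\sum_up_u=1$, so $\sum_u\rho_u=Q$.

The operators $g$ and $p_u$ commute with $\Pi$. Their restrictions to $\operatorname{ran}\Pi$ commute with the negative spectral projector $0\oplus1$ of $g$. The Fermi sea of $\operatorname{ran}\Pi$ is therefore an eigenvector of the second quantizations of these restrictions. Its tensor product with the Fock space of $\operatorname{ran}J$ is the *physical subspace*. There $\rho_u=n_u-\bar n_u$, where $\bar n_u\in[0,1]$ is the periodic density of the free ground state. Hence $H$ is, up to a constant, the restriction of
$$
H_0+W:={:}\mathrm d\Gamma(g){:}+\frac\lambda2D(\rho,\rho)+\frac\lambda2\sum_{u,u'}w(u,u')\rho_u\rho_{u'}+\lambda\sum_u\varphi_u\rho_u .
$$
Here $\rho=\sum_u\rho_u\delta_u$, and $\varphi_u=\sum_{u'}[v(u-u')+w(u,u')]\bar n_{u'}$ is periodic and bounded by (i).

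Write $\rho_u=\sum_{\alpha,\beta}p_u(\alpha,\beta)O_{\alpha\beta}$, with $O_{\alpha\beta}={:}f_\alpha^*f_\beta{:}$. Each $O_{\alpha\beta}$ is a signed neutral word of size at most $3+|x_\alpha-x_\beta|^{1/2}$. By Lemma 1,
$$
|p_u(\alpha,\beta)|\le Ce^{-c|x_\alpha-x|^{1/2}-c|x_\beta-x|^{1/2}} .
$$
Since $\sum_up_u=1$,
$$
\rho=q+\sum_{u,\alpha,\beta}p_u(\alpha,\beta)O_{\alpha\beta}\,(\delta_u-\delta_{x_\alpha})=q+\sum_e\mathsf p_e\,\xi_e .
$$
In the last step, $\delta_u-\delta_{x_\alpha}$ is written as a signed sum of $O(1+|x-x_\alpha|)$ dipoles, in a translation covariant way. For small $\kappa_0$, each $\rho_u$ and each $\mathsf p_e$ has cost at most $C$ at $2\kappa_0$. Now
$$
D(\rho,\rho)-D(q,q)=\sum_e(F_e\mathsf p_e+\mathsf p_eF_e)+\sum_{e,e'}D(\xi_e,\xi_{e'})\,\mathsf p_e\mathsf p_{e'},
$$
and $\sum_{e'}|D(\xi_e,\xi_{e'})|\le C$ by (ii). Move each field to the right using (5), and normal order the words, which have length at most four. The result is a representation of $W$ of cost at most $C\lambda$ whose monomials lie in both classes. ∎

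**Lemma 3.** *Let $(\mathcal X,\mathcal Y)$ be one of $(\mathcal D,\mathcal G)$, $(\mathcal C,\mathcal G)$, $(\mathcal W,\mathcal W)$ and $(\mathcal W_1,\mathcal W)$. For $X\in\mathcal X$, $G_i\in\mathcal Y$ and $0<\delta<\kappa\le\kappa_0$, the following holds in $\mathcal X$:*
$$
\|[\cdots[X,G_1],\dots,G_n]\|_{\kappa-\delta}\le n!\,(C\delta^{-5})^n\|X\|_\kappa\prod_i\|G_i\|_\kappa .
$$
*If $\dot Y=G(t)Y$ and $Y(0)=1$, with $G$ piecewise continuous in $\mathcal Y$ and $b=C\delta^{-5}\int\|G\|_\kappa\,dt\le1/2$, then $\|Y^{\pm1}XY^{\mp1}-X\|_{\kappa-\delta}\le2b\|X\|_\kappa$.*

*Proof.* For monomials, $[\widehat X,\widehat G]$ is the sum of the translates of $\sum_z[\tau_zX,G]$. We claim that the latter is a combination of monomials of $\mathcal X$ of size at most $\sigma(X)+\sigma(G)$, whose coefficients have absolute sum at most $C\sigma(X)\sigma(G)^4$.

For the last two pairs, use $[\omega F_e,\omega']=[\omega,\omega']F_e+F_e(m_{\omega'})\omega\omega'$. Even words commute unless they share a mode, which happens for at most $|\omega||\omega'|$ translations. The other term is summed by (5).

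For the first two pairs, let $X=a_A^*a_BF_{e_1}\cdots F_{e_k}$ and let $I$ be neutral. Then
$$
Xa_I^*=\sum_{B'\subset B\cap I}\pm\,a_A^*a_{I\setminus B'}^*a_{B\setminus B'}\prod_{i=1}^k\big(F_{e_i}+F_{e_i}(m_I)\big). \tag{12}
$$
On expanding the product we get at most $16$ terms, one of which is $a_I^*X$. Each of the others has lower order than $X$. It either requires $B\cap I\ne\varnothing$, which holds for at most $4|I|$ translations, or contains a number $F_{e_i}(m_I)$, which is summable over translations by (5). So the coefficients of $\sum_z[\tau_zX,a_I^*]$ have absolute sum at most $C\sigma(a_I^*)^4$. The claim follows from this, (5) and
$$
[X,a_I^*F_e]=[X,a_I^*]F_e-F_e(m_X)\,a_I^*X. \tag{13}
$$

Now use $\sigma^pe^{-\delta\sigma}\le(p/\delta)^p$, and pass from $\kappa-\delta/2$ to $\kappa-\delta$ in $n$ equal steps. Each commutator costs a factor $Cn\delta^{-5}\|G_i\|_\kappa$, and $n^n\le e^nn!$. The last assertion follows by summing the Dyson series. ∎

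**Lemma 4.** *There is $c_0>0$ with the following property. Let $0<\delta<\kappa\le\kappa_0$, let $R\in\mathcal N$ with $\|R\|_\kappa\le c_0$, and let $P\in\mathcal G$. Then there are $G\in\mathcal G$ and $R'\in\mathcal N$ such that*
$$
[H_0+R,G]+P\equiv R',\qquad \|G\|_{\kappa-\delta}+\|R'\|_{\kappa-\delta}\le C\delta^{-8}\|P\|_\kappa .
$$

*Proof.* Put $\mathsf L=H_0+R$, so that $\mathsf L\Omega=0$. For a neutral creation polynomial $f=\sum f_Ia_I^*$, not necessarily translation invariant, let $|f|_\kappa$ be its cost. Let $\mathsf L\cdot f$ be the creation polynomial with $(\mathsf L\cdot f)\Omega=\mathsf Lf\Omega$, and use the same notation for other operators.

*Step 1: inversion.* Apply $\widehat X$ to $a_I^*\Omega$, where $X=a_A^*a_BF_{e_1}\cdots F_{e_k}$ is a monomial of $\mathcal N$. The resulting creation words have size at most $\sigma(X)+\sigma(a_I^*)$. Their coefficients have absolute sum at most
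$$
\sum_{z:\,\tau_zB\subset I}\ \prod_{i=1}^k|F_{\tau_ze_i}(m_I)|\le C|I| .
$$
Indeed, if $B\ne\varnothing$ there are at most $|I|$ values of $z$, and Hölder's inequality with (6) for $p=4$ gives $|I|^{1-k/4}(C|I|)^{k/4}$. If $B=\varnothing$, then $2\le k\le4$, and we use (6) with $p=k$. This estimate and Lemma 1 give, respectively,
$$
|R\cdot a_I^*|_\kappa\le Cc_0|I|\,|a_I^*|_\kappa,\qquad|K\cdot a_I^*|_\kappa\le\tfrac\gamma4|I|\,|a_I^*|_\kappa .
$$
The operator $H_{\rm d}$ multiplies $a_I^*\Omega$ by a number that is at least $\gamma|I|$. Choose $c_0$ with $Cc_0\le\gamma/4$. Then $(K+R)H_{\rm d}^{-1}$ has norm at most $1/2$ on polynomials modulo constants. So for every neutral creation polynomial $p$ there is $f$ with
$$
\mathsf L\cdot f+p\in\mathbb C,\qquad|f|_\kappa\le C|p|_\kappa. \tag{14}
$$

*Step 2: the commutator.* By (7) and (12),
$$
[\mathsf L,f]=\mathsf L\cdot f+\sum_ef_eF_e+f', \tag{15}
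$$
where the $f_e$ are creation polynomials and $f'$ consists of monomials of $\mathcal N$ of order at most three. The part of order zero is identified by applying both sides to $\Omega$. The total cost at $\kappa-\delta$ is at most $C\delta^{-4}|f|_\kappa$.

*Step 3: terms with one field.* Let $P=\widehat{pF_e}$. Take $f$ from (14) and put $G=\widehat{fF_e}$. We have
$$
[\mathsf L,fF_e]=[\mathsf L,f]F_e+f[K+R,F_e].
$$
By (15) and (5), this is $(\mathsf L\cdot f)F_e$ plus monomials of $\mathcal N$, whose cost at $\kappa-\delta$ is at most $C\delta^{-4}|p|_\kappa$. By (14) and (6), the translates of $(\mathsf L\cdot f+p)F_e$ add up to a multiple of $Q$. This proves the lemma for such $P$, with exponent $4$ in place of $8$.

*Step 4: terms without a field.* Let $P=\widehat p$, and take $f$ from (14). By (15), $[\mathsf L,\widehat f\,]+P\equiv\sum_e\widehat{f_eF_e}+\widehat{f'}$. Apply Step 3 to each $\widehat{f_eF_e}$, using a loss of $\delta/2$ in each of the two estimates. A general $P$ is treated by summing over a representation. ∎

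**Lemma 5.** *If $X\in\mathcal W_1$ is self-adjoint and $X\Omega=E_0\Omega$, then $\pm(X-E_0)\le C\|X\|_{\kappa_0/16}\,N$.*

*Proof.* Call an operator $Z$ *$b$-bounded* if $|\langle\phi,Z\phi'\rangle|\le b\|N^{1/2}\phi\|\|N^{1/2}\phi'\|$ for all $\phi,\phi'$. Such an operator and its adjoint annihilate $\Omega$. Suppose that each of $Z_1,Z_2$ is an occupation number $n_\alpha$ or a field. Then $\sum_z\tau_zZ_i^2\le CN$ by (6). By the Cauchy–Schwarz inequality, $\widehat{Z_1\omega Z_2}$ is $C$-bounded for every word $\omega$.

A nonzero word $\omega$ is, up to sign, a product over distinct modes of factors $a_\alpha^*$, $a_\alpha$, $n_\alpha$ or $1-n_\alpha$. Replace the factors $1-n_\alpha$ by $1$ one at a time, keeping each remainder. This writes $\omega$ as a signed sum of at most $\sigma(\omega)$ words $\omega'$ with the same displacement. Each $\omega'$ is $1$, $a_A^*$ or $a_A$ with $A\neq\varnothing$, or else satisfies $\omega'=n_\alpha\omega'n_\beta$ for some modes $\alpha,\beta$.

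For words of the last type, both $\widehat{\omega'}$ and $\widehat{\omega'F_e}$ are $C$-bounded. So is $\widehat{a_A^*F_e}$, since $a_A^*=n_\alpha a_A^*$ for $\alpha\in A$, and so is $\widehat{F_e}=c_eQ$. Finally, for $\alpha\in A$,
$$
a_AF_e=F_ea_An_\alpha+F_e(m_A)\,a_A .
$$
Therefore $X=b+X_1+X_2^*+Z$, where $b$ is a scalar, $X_1$ and $X_2$ are creation polynomials without constant term, and $Z$ is $C\|X\|_{\kappa_0/16}$-bounded. The equations $X\Omega=X^*\Omega=E_0\Omega$ give $b=E_0$ and $X_1\Omega=X_2\Omega=0$. A creation polynomial that annihilates $\Omega$ is zero. Hence $X-E_0=Z$. ∎

### A.2. Other proofs

*Proof of Lemma 1.* We use the Gevrey class of functions with $|\partial^\beta f|\le C^{|\beta|+1}(\beta!)^2$. It contains compactly supported bump functions, and it is closed under products and under composition with analytic functions. Its periodic members have Fourier coefficients $O(e^{-c|x|^{1/2}})$. By (BG), the matrix $|h(k)|$ and the spectral projectors $P_\pm(k)$ are analytic.

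Cover the Brillouin zone by finitely many balls of small radius $\eta$ with centers $k_j$. Choose real Gevrey functions $\chi_j$ supported in these balls, with $\sum\chi_j^2=1$. Let $\theta_j(k)=\theta((k-k_j)/\eta)$, where $0\le\theta\le1$ is a fixed Gevrey bump equal to $1$ on the unit ball. Put
$$
g_+=\bigoplus_j\big\{|h(k_j)|+b_j(k)\big\},\qquad b_j(k)=\theta_j(k)\big(|h(k)|-|h(k_j)|\big),
$$
and let $J=((\chi_jP_+)_j,(\chi_jP_-)_j)$. Each block of $g_+$ is a convex combination of matrices that are at least $\gamma$, and it equals $|h(k)|$ on the support of $\chi_j$. Hence $g_+\ge\gamma$, $J^*J=1$ and $gJ=Jh$. Part 3 holds because $J$ is Gevrey.

In each block, choose a basis that diagonalizes $|h(k_j)|$. The function $b_j$ is supported in a ball of radius $O(\eta)$, and $|\partial^\beta b_j|\le C\eta^{1-|\beta|}$ for $|\beta|\le d+1$, with $C$ independent of $\eta$. Its Fourier coefficients are thus at most $C\eta^{d+1}(1+\eta|x|)^{-d-1}$, and their sum is at most $C\eta$. Fix $\eta$ so that the sum in part 2 is at most $\gamma/8$ at $\kappa_0=0$. By dominated convergence, it is at most $\gamma/4$ for small $\kappa_0>0$. ∎

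**Lemma 6.** *If $\alpha\ge d-1$ and $\alpha>0$, then (2) satisfies (LRC) and $v(0)\le C$.*

*Proof.* The Fourier transform of $\phi_s$ is $\pi^{d/2}s^de^{-s^2|k|^2/4}$. Hence $\Phi_s$ is positive definite, and
$$
\Phi_s(0)=\pi^{d/2}(s/L)^d\sum_{0\ne p\in\mathbb L^*}e^{-(s/L)^2|p|^2/4}\le C .
$$
So $v$ is well defined, bounded and positive definite. For $s\ge1$, Poisson summation gives $|\sum_{z\in\Lambda}\Phi_s(y+z)|\le Ce^{-cs^2}$, which proves (i). In what follows we use $s^{-\alpha-1}\le s^{-d}$.

For $s\ge1$, the $j$th derivatives of $\phi_s$ have absolute sum at most $Cs^{d-j}$ over any translate of $\mathbb L$. The left side of (ii) is therefore at most
$$
C\int_1^\infty s^{-1}\min(1,|y'|/s)\,ds\le C|y'|^{1/2}.
$$

By Poisson summation, the Fourier multiplier of $\nabla_rv$ on $\Lambda$ is bounded at $k$ by
$$
C\sum_{p\in k+\mathbb L^*}\int_1^\infty|p|\,e^{-s^2|p|^2/4}\,ds\le C .
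$$
This is (iii) for $p=2$. For $x,y\in\mathbb L$ with $|x|>2|y|$, and $s\ge1$,
$$
|\nabla_r\phi_s(x-y)-\nabla_r\phi_s(x)|\le C|y|s^{-2}e^{-c|x|^2/s^2}.
$$
Integration against $s^{-d}ds$ gives $C|y||x|^{-d-1}$. Summing over lifts from the torus, we obtain
$$
\sum_{x\in\Lambda:\,|x|>2|y|}|\nabla_rv(x-y)-\nabla_rv(x)|\le C .
$$
We now apply the Calderón–Zygmund theorem on spaces of homogeneous type [Coifman and Weiss (1971), Chapter III]. It states that an operator bounded on $\ell^2$, whose kernel and transposed kernel satisfy this Hörmander condition, is bounded on $\ell^p$ for $1<p<\infty$. The bound depends only on $p$, these two constants and the doubling constant. The doubling constant of $\Lambda$ is bounded uniformly in $L$. This gives (iii) for $p=4$, and interpolation gives the rest. ∎

*Proof of Theorem 3.* By Theorem 1, $\mathsf P$ is smooth in $(\vartheta,\lambda)$. Shifting $\vartheta$ by $p\in\mathbb L^*/L$ conjugates $H$ by the gauge transformation $\exp(i\sum_{x,i'}(p\cdot x)n_{(x,i')})$ or its inverse, according to the Fourier convention. These unitaries do not depend on $\vartheta$ or $\lambda$, and they form a representation of $\mathbb L^*/L$.

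Consequently $\sigma_{\rm H}$ is $\mathbb L^*/L$-periodic, and the ground states form a line bundle over the torus of fluxes. The mean of $\sigma_{\rm H}$ is the Chern number of this bundle. It is an integer that depends continuously on $\lambda$, so it is constant. At $\lambda=0$, the many-body curvature is the sum of the band curvatures at the momenta $k+\vartheta$, and the mean is $\mathrm{Ch}$.

It remains to bound the derivatives of $\sigma_{\rm H}$ of order $j$, uniformly in $L$. A function with such bounds and with periods $O(1/L)$ differs from its mean by $O(L^{-j})$.

Fix $\vartheta$ and the corresponding isometry $J$. For $\zeta\in[-1,1]^2$ and small $\eta>0$, put
$$
W(\zeta)=W+{:}\mathrm d\Gamma\big(J(h_{\vartheta+\eta\zeta}-h_\vartheta)J^*\big){:}\,.
$$
On the physical subspace, which does not depend on $\zeta$, the operator $H_0+W(\zeta)$ equals $H$ at $\vartheta+\eta\zeta$ up to a constant.

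Now let the coefficients of monomials be functions in $C^{j+1}([-1,1]^2)$, and replace their absolute values by the norm $\sum_{|\beta|\le j+1}\|\partial^\beta c\|_\infty/\beta!$. Sections A.1.2 and A.1.3 and Lemmas 3 and 4 use only sums, products, complex conjugates and convergent series of coefficients. The only divisions are by eigenvalues of $H_{\rm d}$, which do not depend on $\zeta$. Since the new norm is complete and submultiplicative, those arguments hold with the same constants.

In this norm, $\|W(\zeta)\|_{\kappa_0}\le C\lambda+C_j\eta$. This is small enough if $\lambda_0$ is small and $\eta$ is chosen depending on $j$. We obtain $U(\zeta)$ satisfying (11) in the new norm, and $U(\zeta)\Omega$ is the ground state by Section A.1.4.

Let $A_i=U^*\partial_{\zeta_i}U$. Duhamel's formula gives $V^*\partial_{\zeta_i}V=\int V(t)^*(\partial_{\zeta_i}S(t))V(t)\,dt$ for each partial product. By (11) and Lemma 3, both $A_i$ and $[A_1,A_2]$ have norm at most $C_j$ in $\mathcal W$ at $\kappa_0/32$, with coefficients in $C^j$. Finally,
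$$
\sigma_{\rm H}(\vartheta+\eta\zeta)=-\frac{2\pi i}{\eta^2L^2}\,\langle\Omega,[A_1,A_2]\Omega\rangle .
$$
Every word satisfies $|\langle\Omega,\widehat\omega\,\Omega\rangle|\le L^2$. The right side is therefore bounded in $C^j$, uniformly in $L$ and $\vartheta$. ∎
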